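\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{T}{Theorem}[section]
\newtheorem{Cor}[T]{Corollary}
\newtheorem{TL}[T]{Lemma}
\newtheorem{Prop}[T]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[T]{Remark}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\calo}{\mathcal O}
\newcommand{\ov}[1]{\overline{#1}}

\title{Discriminants, conductors\\ and finiteness of ample divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove an analogue of Hermite's theorem for the discriminants and conductors of projective duality. Let $X$ be a smooth projective variety over a number field, with a non-zero holomorphic form of top degree. In any ample linear system on $X$, only finitely many divisors, smooth or not, have their conductor supported on a given finite set of primes. In particular the Shafarevich conjecture holds for the hyperplane sections of $X$. The complement of the dual variety has finitely many integral points, and so does every equisingular stratum inside the dual variety. There is no condition on the dimension, the degree or the monodromy.
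\end{abstract}

\tableofcontents

\section{Introduction}

Two classical theorems say that a discriminant is rarely a unit. Let $K$ be a number field, $S$ a finite set of places containing the archimedean ones, and $\calo_S$ the ring of $S$-integers. By Hermite, $K$ has finitely many extensions of given degree with discriminant supported on $S$. By Siegel, the equation
$$-16(4a_4^3+27a_6^2)=c$$
has finitely many solutions in $\calo_S$ when $c\neq 0$. Shafarevich deduced that finitely many elliptic curves over $K$ have minimal discriminant supported on $S$. In both statements the discriminant can be replaced by the conductor, by the conductor-discriminant formula and by Ogg's formula.

The local half of this picture was carried over to projective duality by Eriksson \cite{E}. For a smooth variety $X\subseteq\bb P^M$, the discriminant $\Delta_X$ is the equation of the dual variety, which parametrizes the singular hyperplane sections \cite{GKZ}. Eriksson expresses its valuation by a localized Chern class. For regular models, Bloch's formula then relates it to the Artin conductor. The global half is the Shafarevich conjecture for hyperplane sections. It asks whether, up to automorphisms of $X$, only finitely many sections have discriminant supported on $S$.

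For a curve $X$ this question goes back to Siegel and to Birch and Merriman \cite{BM}. For a surface the sections are curves, and Faltings' theorem \cite{F83} applies. In higher dimension, Javanpeykar and Loughran \cite{JL} treat complete intersections of Hodge level at most one. Lawrence and Venkatesh \cite{LV} show that hypersurfaces of large dimension and degree with good reduction are not Zariski dense. To pass from non-density to finiteness, their method needs large monodromy on every subvariety of the parameter space. Lawrence and Sawin \cite{LS} achieved this when $X$ is an abelian variety, with a numerical restriction in dimension three. That is the closest earlier result. It has been extended to other subvarieties of abelian varieties \cite{KM,Lu}, and there is related work on tori \cite{Ji}. All these arguments twist by characters of the fundamental group of the ambient group, so they are not available when $X$ is simply connected.

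We prove finiteness for every $X$ of positive geometric genus. The natural statement concerns a conductor, and it also covers singular divisors, for which the discriminant is zero. We fix the notation. Let $X$ be a smooth projective geometrically integral variety of dimension $n\geq1$ over $K$, and $L$ an ample line bundle. Let $\ell$ be a prime. Take $S$ so large that $\ell\in\calo_S^*$ and that $(X,L)$ has a smooth projective model $(\mc X,\mc L)$ over $\calo_S$, with $H^0(\mc X,\mc L)$ free and compatible with base change. A divisor $H\in|L|(K)$ then has a reduction $H_v\subset\mc X_v$ at each $v\notin S$. There is a specialization map
$$\op{sp}_v: H^n_c\big((\mc X_v\setminus H_v)_{\ov{k(v)}},\bb Q_\ell\big)\longrightarrow H^n_c\big((X\setminus H)_{\ov K},\bb Q_\ell\big),$$
whose image is fixed by inertia. We define the \emph{conductor exponent} of $H$ at $v$ by
$$f_v(H)=\dim\op{coker}(\op{sp}_v)+\op{Sw}_v H^n_c\big((X\setminus H)_{\ov K},\bb Q_\ell\big),$$
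where $\op{Sw}_v$ is the Swan conductor. This is a middle degree version of the Artin conductor of \cite{E}. It vanishes exactly when $\op{sp}_v$ is surjective, and in particular when $H_v$ is smooth.

\begin{T}\label{thm:main}
Suppose that $H^0(X,K_X)\neq0$. Then only finitely many divisors $H\in|L|(K)$ satisfy $f_v(H)=0$ for all $v\notin S$.
\end{T}

The divisors may be singular, reducible or non-reduced, and $|L|$ may have base points. For smooth divisors we obtain:

\begin{Cor}[Shafarevich conjecture]\label{cor:smooth}
Suppose that $X_{\ov K}$ has a finite \'etale cover of positive geometric genus. Then only finitely many $H\in|L|(K)$ have smooth reduction at all $v\notin S$. If $L$ is very ample and $c\in K^*$, the equation
$$\Delta_X(F)=c$$
has finitely many solutions $F\in H^0(\mc X,\mc L)$.
\end{Cor}

The same finiteness holds inside the discriminant locus:

\begin{Cor}\label{cor:strata}
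Suppose that $H^0(X,K_X)\ne0$. Let $Z\subseteq|L|$ be a locally closed subvariety over which the family of complements $X\setminus H$ is topologically locally trivial, for some embedding $K\subset\bb C$. Then every separated model of $Z$ of finite type over $\calo_S$ has finitely many $\calo_S$-points.
\end{Cor}

This applies for instance to the Severi varieties of divisors with a given number of nodes and no other singularities. In Section \ref{sec:arith} we also deduce the theorem of Lawrence and Sawin without its restriction in dimension three, and a statement for arbitrary $X$ with one fixed auxiliary divisor. We do not prove the Shafarevich conjecture for hypersurfaces in $\bb P^n$, and our results are not effective.

The proof uses neither $p$-adic Hodge theory nor a computation of monodromy groups. Consider a compactified family of divisors. Along a boundary component $D$, the cohomology classes which survive the degeneration span a subspace of $H^n_c(X\setminus H)$. We call $D$ \emph{split} if this subspace has infinite orbit under monodromy. In Section \ref{sec:periods} we pair a holomorphic $n$-form on $X$ with the forms having poles along $H$. This gives a rational section of a negative line bundle, and we show that all its poles are split. So the split components always account for a fixed proportion of the height. In Section \ref{sec:covers} we show, by the subspace theorem, that their contribution at the places of $S$ is negligible. At the other places they contribute nothing if the conductor vanishes.

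The argument of Section \ref{sec:covers} follows Siegel's idea of improving an approximation theorem on \'etale covers, in the form given by Corvaja and Zannier \cite{CZ}. Related uses of covers appear in \cite{F02,MR,AM}, and level covers of a period map are used in \cite{ELV} to count integral points. The pairing of Section \ref{sec:periods} is modelled on the cup product of rational integrals studied by Carlson and Griffiths \cite{CG}.

\section{Divisors and periods of a holomorphic form}\label{sec:periods}

In this section $X$ is a smooth connected projective variety of dimension $n$ over $\bb C$, the line bundle $L$ is ample, and $0\ne\omega\in H^0(X,K_X)$. Let $p:U\to|L|$ be the complement of the universal divisor, with fibers $U_H=X\setminus H$. The sheaf $R^np_!\bb Q$ is constructible, with stalks $H^n_c(U_H,\bb Q)$.

Let $\rho:\ov Z\to|L|$ be a morphism from a smooth connected projective variety, and put $\mc F=\rho^*R^np_!\bb Q$. Choose a dense open $Z\subseteq\ov Z$ on which $\mc F$ is a local system, and let $V$ be its stalk at a base point.

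Let $D\subset\ov Z$ be a prime divisor. Choose a smooth dense open $D^\circ\subseteq D$ which meets no other component of $\ov Z\setminus Z$, and on which $\mc F$ is locally constant. An element of $\mc F_x$, for $x\in D^\circ$, extends to a neighbourhood of $x$. This gives the specialization map from $\mc F_x$ to the nearby stalks. Its images form a local subsystem of $\mc F$ on a punctured tubular neighbourhood of $D^\circ$. After choosing a path to the base point we get a subspace
$$I_D\subseteq V.$$
It is stable under the image $G_D\subseteq\pi_1(Z)$ of the fundamental group of that punctured neighbourhood.

We say that $D$ is \emph{split} if the orbit of $I_D$ under $\pi_1(Z)$ is infinite. This does not depend on the choices. If $D$ meets $Z$, then $I_D=V$. So the split divisors are among the components of $\ov Z\setminus Z$.

\begin{T}\label{thm:big}
There are an integer $k\geq1$ and an effective divisor $E$ on $\ov Z$, all of whose components are split, such that
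$$H^0\big(\ov Z,\calo(E)\otimes\rho^*\calo(-k)\big)\neq0.$$
\end{T}

We first construct the section. For $H\in|L|$ there is an exact sequence of mixed Hodge structures
$$H^{n-1}(H)\to H^n_c(U_H)\to H^n(X)\to H^n(H).$$
Since $\dim H=n-1$, the step $\op{Fil}^n$ of the Hodge filtration vanishes on the two outer terms \cite[8.2.4]{D}. By strictness,
\begin{equation}\label{eq:top}
\op{Fil}^nH^n_c(U_H,\bb C)\xrightarrow{\ \sim\ }\op{Fil}^nH^n(X,\bb C)=H^0(X,K_X).
\end{equation}
Let $\omega_H$ be the preimage of $\omega$. Let $F\in H^0(X,L)$ be an equation of $H$, and let $g\in H^0(X,K_X\otimes L^k)$. Then $g/F^k$ is a closed $n$-form on $U_H$. Using Poincar\'e duality on $U_H$, we put
$$\tau_g(F)=\int_{U_H}\omega_H\cup\Big[\frac g{F^k}\Big].$$
This function of $F\neq 0$ is homogeneous of degree $-k$.

For example, let $X$ be the elliptic curve $y^2=f(x)$, with $L$ given by twice the origin and $\omega=dx/y$. For $F=x-c$, $k=2$ and $g=\omega$, a residue computation gives $\tau_g(F)=\pm4\pi i/f(c)$. The poles occur where the two points of $H$ collide.

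\begin{TL}\label{lem:tau}
There are $k\geq1$ and $g\in H^0(X,K_X\otimes L^k)$ such that $\tau_g$ agrees, on a dense open subset of $\ov Z$, with a non-zero rational section of $\rho^*\calo(-k)$.
\end{TL}

\begin{proof}
Resolve the generic member of the family and spread out. After shrinking $Z$, we get a projective morphism $\mu:\widetilde X\to X\times Z$ with the following properties. It is an isomorphism over $U_Z$, the variety $\widetilde X$ is smooth over $Z$, and $B=\widetilde X\setminus U_Z$ is a relative normal crossings divisor.

The cohomology of the fibers of $U_Z$ is computed by $\Omega^\bullet_{\widetilde X/Z}(\log B)$. Their cohomology with compact supports is computed by $\Omega^\bullet_{\widetilde X/Z}(\log B)(-B)$. The relative hypercohomology sheaves are algebraic vector bundles, compatible with base change. Up to a constant, Poincar\'e duality is the wedge product followed by the trace, so it is algebraic too.

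The last term of the second complex is $\Omega^n_{\widetilde X/Z}$, and $\mu^*\omega$ represents $\omega_H$. If $F$ is a local algebraic generator of $\rho^*\calo(-1)$, then $g/F^k$ is a closed algebraic relative form on $U_Z$. Its class is an algebraic section of the relative de Rham cohomology. Hence, for every $g$, the expression $\tau_g(F)F^{\otimes k}$ is a regular section of $\rho^*\calo(-k)$ over $Z$.

Now fix a point of $Z$, with divisor $H$ and equation $F$. Since $L$ is ample, $U_H$ is affine. By Grothendieck's theorem \cite{G}, $H^n(U_H,\bb C)$ is spanned by the algebraic $n$-forms on $U_H$. Each of these can be written as $g/F^k$ with $k\geq1$. As $\omega_H\neq0$, some $\tau_g(F)$ is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:big}]
Take $g$ as in the lemma, and let $E$ be the polar divisor of $\tau_g$. It suffices to show that $\tau_g$ has no pole along a prime divisor $D$ which is not split.

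Choose a smooth connected algebraic curve $C$ which crosses $D$ transversally at a general point $0\in D^\circ$. Near $0$, let $F_t$ be a generator of $\rho^*\calo(-1)|_C$. Write $U_t$ and $\omega_t$ for the corresponding complements and classes. We must show that $\tau_g(F_t)$ stays bounded as $t\to0$.

On a dense open $C^\circ\subseteq C\setminus\{0\}$, the groups $V_t=H^n_c(U_t,\bb Q)$ form an admissible variation of mixed Hodge structure $\bb V$. The facts we use about such variations are listed in the appendix. For $t$ near $0$, let
$$I_t=\op{im}\big(\op{sp}:H^n_c(U_0,\bb Q)\to V_t\big).$$
By hypothesis this subspace has finite orbit under $\pi_1(C^\circ)$. Boundedness can be checked on a finite cover of $C$. So we may assume that $I_t$ extends to a local subsystem $\bb I\subseteq\bb V$ on $C^\circ$, and that the monodromy of $\bb V$ at $0$ is unipotent.

\emph{Step 1: $\omega_t$ lies in $I_t\otimes\bb C$.} Specialization is a morphism of mixed Hodge structures from $H^n_c(U_0)$ to the limit $V_{\lim}$. So the limit of $\bb I$ is a mixed Hodge substructure of $V_{\lim}$. By Lemma \ref{lem:sub}, $I_t$ is a mixed Hodge substructure of $V_t$ for every $t\in C^\circ$.

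Specialization commutes with the maps to $H^n(X)$. Hence $I_t$ and $H^n_c(U_0)$ have the same image in $H^n(X)$. Applying \eqref{eq:top} to the divisor $F_0=0$, we see that the complexification of this image contains $\omega$. By strictness, $\omega$ lifts to $\op{Fil}^n(I_t\otimes\bb C)$. By \eqref{eq:top} again, this lift is $\omega_t$.

\emph{Step 2: the coordinates of $\omega_t$ are holomorphic at $0$.} Let $\ov{\mc V}$ be the canonical extension of $\bb V\otimes\calo$ across $0$. The morphism $\bb V\to H^n(X)$ induces a map of vector bundles
$$\op{Fil}^n\ov{\mc V}\longrightarrow H^0(X,K_X)\otimes\calo,$$
which is an isomorphism on $C^\circ$. Let $\bb K$ be the kernel of $\bb V\to H^n(X)$. It has $\op{Fil}^n=0$, and therefore so does its limit. The inclusion of that limit in $V_{\lim}$ is strict. Thus the displayed map is injective on the fiber at $0$, and so it is an isomorphism there too. It follows that $t\mapsto\omega_t$ extends to a holomorphic section of $\ov{\mc V}$.

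Choose $\gamma_1,\dots,\gamma_a\in H^n_c(U_0,\bb Q)$ whose specializations form a basis of $I_t$. These specializations are single-valued flat sections near $0$. They are therefore part of a frame of $\ov{\mc V}$. By Step 1,
$$\omega_t=\sum_j c_j(t)\op{sp}(\gamma_j),$$
with functions $c_j$ holomorphic at $0$.

\emph{Step 3: conclusion.} Represent $\gamma_j$ by a closed smooth form with compact support in $U_0$. For small $t$, the section $F_t$ does not vanish on this support, and the same form represents $\op{sp}(\gamma_j)$ on $U_t$. Hence
$$\tau_g(F_t)=\sum_jc_j(t)\int_X\gamma_j\wedge\frac g{F_t^k}.$$
Each term is holomorphic at $t=0$.
\end{proof}

\begin{remark}
Apply the theorem to a curve $\ov Z$ with $\rho$ non-constant. Then $E\neq0$. So the strata of Corollary \ref{cor:strata} contain no complete curves.
\end{remark}

\section{Towers of coverings and the subspace theorem}\label{sec:covers}

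We normalize absolute values so that the product formula holds and heights are invariant under extension of the number field. For a Cartier divisor $D$ on a projective variety, we write $\lambda_{D,v}$ for its local heights and $h_D=\sum_v\lambda_{D,v}$ for its height. We use the subspace theorem of Schmidt and Schlickewei in the following form \cite[Theorem 7.2.2]{BG}. Let $S'$ be a finite set of places of a number field $K'$. For each $w\in S'$, let $s_{w,1},\dots,s_{w,r}$ be independent linear forms in $r$ variables over $K'$. Then
\begin{equation}\label{eq:subspace}
\sum_{w\in S'}\sum_{j=1}^r\log\frac{\|x\|_w}{|s_{w,j}(x)|_w}\leq(r+1)h(x)
\end{equation}
for all $x\in\bb P^{r-1}(K')$ outside finitely many hyperplanes.

Let $\ov Z$ be a smooth projective geometrically integral variety of dimension $m\geq1$ over $K$. Let $Z$ be the complement of a simple normal crossings divisor, and $D$ a geometrically irreducible component of that divisor. For a connected finite \'etale cover $Y\to Z_{\ov K}$, we write $\pi:\ov Y\to\ov Z_{\ov K}$ for the normalization of $\ov Z_{\ov K}$ in $Y$.

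\begin{Prop}\label{prop:siegel}
Let $\Sigma\subseteq Z(K)$. Suppose that there are connected Galois \'etale covers $Y\to Z_{\ov K}$ for which $\pi^{-1}(D)$ has arbitrarily many irreducible components. Suppose also that, for each of these covers, all the points above $\Sigma$ are defined over one number field. Let $A$ be ample and $\epsilon>0$. Then
$$\sum_{v\in S}\lambda_{D,v}(P)\leq\epsilon\,h_A(P)+O(1)$$
for all $P\in\Sigma$ outside a proper closed subset of $\ov Z$.
\end{Prop}

\begin{proof}
Replacing $A$ by a multiple, we may assume that $A$ and $A+D$ are very ample. Fix an integer $t\geq4/\epsilon$. Choose one of the covers such that the number $N$ of components of $\pi^{-1}(D)$ satisfies
\begin{equation}\label{eq:N}
N>2mt(1+t)^{m-1}\frac{(A^{m-1}\cdot D)}{(A^m)}.
\end{equation}
Put $\delta=\deg\pi$ and $A'=\pi^*A$.

These $N$ components are disjoint. Indeed, locally in the analytic topology, $\ov Y$ is a quotient of a cover obtained by extracting roots of the boundary coordinates. On such a cover the preimage of $D$ is a single coordinate hyperplane. So $\pi^{-1}(D)$ is locally irreducible. We can thus write
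$$\pi^*D=D_1+\dots+D_N,$$
where the $D_i$ are disjoint effective Cartier divisors. The Galois group permutes them transitively, so
$$(A'^{\,m-1}\cdot D_i)=\frac\delta N\,(A^{m-1}\cdot D).$$

For a large integer $b$, let $W=H^0(\ov Y,bA')$. Its dimension is
$$r=\delta\,(A^m)\frac{b^m}{m!}+O(b^{m-1}).$$
The subspace $W_i=H^0(\ov Y,bA'-tbD_i)$ has codimension at most
$$\sum_{j=0}^{tb-1}h^0(D_i,bA'-jD_i)=\sum_{j=0}^{tb-1}h^0(D_i,bA'-j\pi^*D).$$
For each $j$, choose a section of $j(A+D)+(tb-j)A$ which does not vanish identically on $D$. As $\ov Y$ is normal, $D_i$ has no embedded points, so this section is not a zero divisor on $D_i$. Multiplying by it shows that each term of the sum is at most $h^0(D_i,(1+t)bA')$. Hence
$$\op{codim}W_i\leq\frac\delta N\,(A^{m-1}\cdot D)\,\frac{t(1+t)^{m-1}}{(m-1)!}\,b^m+O(b^{m-1}).$$
By \eqref{eq:N}, we can fix $b$ such that $bA'$ is very ample and $\dim W_i\geq r/2$ for all $i$. Extend a basis of $W_i$ to a basis $s_{i,1},\dots,s_{i,r}$ of $W$.

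Let $K'$ be a number field over which the cover, the $D_i$, these bases and all the points above $\Sigma$ are defined. Let $S'$ be the set of places above $S$. Embed $\ov Y$ in $\bb P^{r-1}$ by $W$. Let $P\in\Sigma$, and let $Q\in Y(K')$ lie above it. Since the $D_i$ are disjoint, for each $w\in S'$ there is an index $i(w)$ with
$$\lambda_{D_{i(w)},w}(Q)=\lambda_{D,w}(P)+O(1).$$
At least $r/2$ of the sections $s_{i(w),j}$ vanish on $tbD_{i(w)}$. Local heights of effective divisors are bounded below. Therefore
$$\sum_{j=1}^r\log\frac{\|Q\|_w}{|s_{i(w),j}(Q)|_w}\geq\frac{rtb}2\,\lambda_{D,w}(P)+O(1).$$
There are finitely many possible functions $w\mapsto i(w)$. Applying \eqref{eq:subspace} to each of them gives
$$\frac{rtb}2\sum_{v\in S}\lambda_{D,v}(P)\leq(r+1)\,b\,h_A(P)+O(1),$$
unless $Q$ lies on one of finitely many hyperplanes. None of these contains $\ov Y$, and $\pi$ is finite. So the exceptional $P$ lie in a proper closed subset of $\ov Z$. Finally $2(r+1)/(rt)\leq4/t\leq\epsilon$.
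\end{proof}

\section{Case of number fields}\label{sec:arith}

We return to the notation of the introduction, and fix an embedding $\ov K\subset\bb C$. Let $\bb P$ be the projective space of lines in $H^0(\mc X,\mc L)$, over $\calo_S$. Let $p:\mc U\to\bb P$ be the complement of the universal divisor. The sheaf $R^np_!\bb Z_\ell$ is constructible, and its formation commutes with base change. Let $\mc G$ be its quotient by its torsion subsheaf. The maps $\op{sp}_v$ are specialization maps of $\mc G\otimes\bb Q_\ell$. Over $\bb C$, the comparison theorem identifies $\mc G\otimes\bb Q_\ell$ with $R^np_!\bb Q\otimes\bb Q_\ell$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The surjectivity of $\op{sp}_v$ is unaffected by finite extensions of $K$. We may therefore enlarge $K$ and $S$ during the proof.

Suppose that infinitely many divisors satisfy the condition. Let $Z_0\subseteq|L|$ be a component of positive dimension of their Zariski closure. It has a dense set of rational points, so it is geometrically irreducible. Choose a smooth dense open $Z\subseteq Z_0$ on which $\mc G$ is lisse. Let $\Sigma$ be the set of our divisors which lie in $Z$. It is Zariski dense.

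By resolution of singularities, $Z$ has a smooth projective compactification $\ov Z$ with simple normal crossings boundary, such that the inclusion extends to $\rho:\ov Z\to|L|$. Enlarge $K$ so that the boundary components are geometrically irreducible. Enlarge $S$ so that $\ov Z$ has a smooth projective model $\ov{\mc Z}$ over $\calo_S$ and $\rho$ extends to $\ov{\mc Z}\to\bb P$. We write $\mc F=\rho^*\mc G\otimes\bb Q_\ell$ on $\ov{\mc Z}$. Fix an ample divisor $A$ on $\ov Z$. Let $D$ be a split boundary component, and $\mc D$ its closure in $\ov{\mc Z}$.

\emph{Step 1: a point $P\in\Sigma$ does not meet $\mc D$ at any $v\notin S$.} Let $x$ be a geometric point above the reduction of $P$ at $v$. Let $T$ be the spectrum of the strict henselization of $\ov{\mc Z}$ at $x$. Since $T$ is regular and local, the preimage $T_Z$ of $Z$ is irreducible. The sheaf $\mc F$ is lisse on $T_Z$, and specialization gives a map from the constant sheaf $\mc F_x$ to $\mc F|_{T_Z}$.

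At a geometric point of $T_Z$ above $P$, this map is $\op{sp}_v$, which is surjective. It is therefore surjective everywhere on $T_Z$, and in particular at the generic point. Suppose that $x$ lies on $\mc D$. Then the map to the generic stalk factors through the stalk of $\mc F$ at a geometric generic point of $D$. The specialization map from that stalk has rank $\dim I_D$. So $I_D=V$, which is impossible since $D$ is split.

Using the model to define the local heights outside $S$, we conclude that
$$h_D(P)=\sum_{v\in S}\lambda_{D,v}(P)+O(1)\qquad(P\in\Sigma).$$

\emph{Step 2: the hypotheses of Proposition \ref{prop:siegel} hold.} Let $\Lambda\subset V$ be the image of the integral cohomology. For $e\geq1$, the scheme of bases of $\mc G/\ell^e$ is finite \'etale over $Z$. Let $Y_e$ be one of its geometric components. It is the Galois cover of $Z_{\ov K}$ whose group $\Gamma_e$ is the image of $\pi_1(Z(\bb C))$ in $\op{GL}(\Lambda/\ell^e)$.

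The number of components above $D$ in $\ov Y_e$ is the index of the image of $G_D$ in $\Gamma_e$. Since $G_D$ preserves $I_D$, this index is at least the size of the orbit of the submodule
$$(I_D\cap\Lambda)/\ell^e\subseteq\Lambda/\ell^e.$$
The orbit of $I_D\cap\Lambda$ is infinite. Finitely many distinct saturated sublattices remain distinct modulo $\ell^e$ for large $e$. So the number of components tends to infinity with $e$.

Let $P\in\Sigma$ and $v\notin S$. As $\op{sp}_v$ is surjective, inertia at $v$ acts trivially on the stalk of $\mc F$ at $P$. It then acts trivially on the stalk of $\mc G$, which is a lattice in it, and on that of $\mc G/\ell^e$. So, for fixed $e$, the points above $P$ in the scheme of bases have bounded degree and are unramified outside $S$. By Hermite's theorem, they are all defined over one number field.

Proposition \ref{prop:siegel} and Step 1 now give, for every $\epsilon>0$,
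\begin{equation}\label{eq:small}
h_D(P)\leq\epsilon\,h_A(P)+O(1)
\end{equation}
for $P\in\Sigma$ outside a proper closed subset.

\emph{Step 3: conclusion.} Take $E$ and $k$ from Theorem \ref{thm:big}. The divisor $E$ is defined over $K$, so $\calo(E)\otimes\rho^*\calo(-k)$ has a non-zero section over $K$. Outside its zero locus,
$$k\,h(\rho(P))\leq h_E(P)+O(1).$$
Since $\rho$ is birational onto its image, $\rho^*\calo(1)$ is big. So there is a constant $c>0$ such that $h_A(P)\leq c\,h(\rho(P))+O(1)$ outside a proper closed subset. Apply \eqref{eq:small} to the components of $E$, with $\epsilon$ small enough. We obtain
$$h_A(P)\leq\tfrac12h_A(P)+O(1)$$
for all $P\in\Sigma$ outside a proper closed subset. By Northcott's theorem there are finitely many such $P$. This contradicts the density of $\Sigma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
After enlarging $K$ and $S$, the cover extends to a finite \'etale morphism $\mc X'\to\mc X$, with $X'$ geometrically connected. Pulling back divisors is injective, and preserves ampleness and smoothness. So we may assume that $H^0(X,K_X)\ne0$. If $H_v$ is smooth, smooth proper base change for $\mc X$ and for the closure of $H$ shows that $\op{sp}_v$ is bijective. Theorem \ref{thm:main} gives the first claim.

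Let $L$ be very ample. As $X$ is not uniruled, its dual variety is a hypersurface \cite[Chapter 1]{GKZ}. Enlarge $S$ so that $c$ is a unit, $\Delta_X$ has coefficients in $\calo_S$, and the closed subset of $\bb P$ parametrizing singular divisors lies in $\Delta_X=0$. A solution $F$ then defines a divisor with smooth reduction outside $S$. Each divisor comes from at most $\deg\Delta_X$ solutions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:strata}]
By the comparison theorem, $\mc G/\ell$ is locally constant on $Z$. After enlarging $S$, the given model $\mc Z$ is a subscheme of $\bb P$ on which $\mc G/\ell$ is locally constant. Since $\mc G$ is torsion free, it is lisse on $\mc Z$. So $\op{sp}_v$ is bijective for every $H\in\mc Z(\calo_S)$ and every $v\notin S$.
\end{proof}

We give two further consequences. The first is the theorem of \cite{LS}, now with no exception in dimension three.

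\begin{Cor}
Let $X$ be an abelian variety over $K$ with good reduction outside $S$. Up to translation by $X(K)$, each ample N\'eron--Severi class contains finitely many hypersurfaces over $K$ with smooth reduction outside $S$.
\end{Cor}

\begin{proof}
Let $L$ be the line bundle of one such hypersurface, and $\phi_L:X\to\op{Pic}^0(X)$ the associated isogeny. By the Mordell--Weil theorem, $\phi_L(X(K))$ has finite index in $\op{Pic}^0(X)(K)$. So every hypersurface in the class has a translate in one of finitely many linear systems. Translation preserves good reduction, and Corollary \ref{cor:smooth} applies.
\end{proof}

The second has no hypothesis on the genus of $X$.

\begin{Cor}
Let $M$ be a line bundle on $X$ with $H^0(X,K_X\otimes M)\neq0$, and fix a smooth non-empty divisor $B\in|M^2|$. Only finitely many $H\in|L|(K)$ have reductions which are smooth and transverse to those of $B$ at all $v\notin S$.
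\end{Cor}

\begin{proof}
The double cover $X'\to X$ branched along $B$ is smooth, and $H^0(X',K_{X'})$ contains $H^0(X,K_X\otimes M)$. Enlarge $S$ so that $2$ is a unit, $B$ has smooth reduction and the cover extends over $\calo_S$. The preimage of $H$ in $X'$ then has smooth reduction outside $S$. Apply Corollary \ref{cor:smooth} to $X'$.
\end{proof}

\begin{remark}
The exponent $f_v(H)$ cannot be replaced by the conductor of the Galois representation alone. Let $X$ be an elliptic curve of positive rank, and $H=(P)+(-P)$ with $P$ of infinite order. Then $H^1_c(X\setminus H)$ is the extension of $H^1(X)$ given by the Kummer class of $2P$. It is unramified outside $S$ for every $P$. On the other hand, $f_v(H)=0$ exactly when $2P$ does not reduce to the origin. In this case Theorem \ref{thm:main} is Siegel's theorem.
\end{remark}

\begin{remark}
Some hypothesis on $X$ is needed. For $X=\bb P^n$, the group $\op{GL}_{n+1}(\calo_S)$ produces infinitely many hypersurfaces with the same conductor. Finiteness modulo this group is the conjecture of \cite{JL}. Our proof does not reach it, because $\bb P^n$ has no class which, like $\omega$ in \eqref{eq:top}, survives every degeneration of the divisor.
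\end{remark}

\appendix

\section{Flat subspaces and limit mixed Hodge structures}

We collect here the results of Hodge theory used in Section \ref{sec:periods}. Let $C$ be a smooth connected complex algebraic curve, $0\in C$, and $C^\circ\subseteq C\setminus\{0\}$ a dense open subset. Admissible graded-polarizable variations of mixed $\bb Q$-Hodge structure on $C^\circ$ form an abelian category, stable under tensor operations. Let $\bb V$ be such a variation, with unipotent monodromy at $0$. We use the following facts, for which see \cite{SZ}, \cite{Sa} and \cite[Chapter 14]{PS}.

\begin{enumerate}
\item The Hodge filtration extends to a filtration by subbundles of Deligne's canonical extension $\ov{\mc V}$. Together with the relative monodromy filtration, it defines a mixed Hodge structure $V_{\lim}$ on the fiber at $0$. The functor $\bb V\mapsto V_{\lim}$ is exact and commutes with tensor operations.
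\item Let $q:W\to C$ be a quasi-projective morphism. On a small enough $C^\circ$, the sheaf $R^iq_!\bb Q$ is an admissible variation, with fibers $H^i_c(W_t)$. Its monodromy at $0$ becomes unipotent on a finite cover. The specialization map $H^i_c(W_0)\to V_{\lim}$ is then a morphism of mixed Hodge structures. It is induced by the canonical map from restriction to nearby cycles, applied to the complex of mixed Hodge modules $q_!\bb Q$.
\item (Theorem of the fixed part, \cite[4.19]{SZ}.) The space $H^0(C^\circ,\bb V)$ has a mixed Hodge structure which makes it a constant subvariation of $\bb V$.
\end{enumerate}

The next lemma is a standard consequence.

\begin{TL}\label{lem:sub}
Suppose that the monodromy of $\bb V$ preserves a lattice. Let $\bb I\subseteq\bb V$ be a rational local subsystem whose limit $I_{\lim}$ is a mixed Hodge substructure of $V_{\lim}$. Then $I_t$ is a mixed Hodge substructure of $V_t$ for every $t\in C^\circ$.
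\end{TL}

\begin{proof}
Let $a$ be the rank of $\bb I$. The monodromy acts on $\det\bb I$ by $\pm1$. After a cover of degree at most two, we may regard $\det\bb I$ as a line in
$$\Phi=H^0\big(C^\circ,\textstyle\bigwedge^a\bb V\big).$$
By the first and third facts, $\Phi$ is a mixed Hodge substructure of $\bigwedge^aV_{\lim}$, and of each $\bigwedge^aV_t$. The line $\det\bb I$ is a substructure of $\bigwedge^aV_{\lim}$ by hypothesis. It is therefore a substructure of $\Phi$, and so of $\bigwedge^aV_t$. The wedge product now gives a morphism of mixed Hodge structures
$$V_t\longrightarrow\textstyle\bigwedge^{a+1}V_t\otimes(\det I_t)^{-1},$$
whose kernel is $I_t$.
\end{proof}

\end{document}
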